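\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\mb}{\mathbf}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{Stable blowup for wave equations in higher dimensions below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

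\begin{abstract}
We study $\partial_t^2u-\Delta u=u^p$ for the cubic and all higher integer powers, in every dimension $d\ge5$ and without symmetry. For each $2\le q\le\infty$ we show that the ODE blowup is stable in $W^{s,q}\times W^{s-1,q}$ if and only if $s>\frac{d-1}2-\frac2{p-1}+\frac1q$. Here $q=\infty$ refers to H\"older--Zygmund spaces, for which the threshold lies half a derivative below the scaling regularity. We also settle all Besov spaces at the threshold, apart from one space in dimension five.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave equation with a power nonlinearity}
Let $d\ge5$ and let $p\ge3$ be an integer. We consider real solutions of
\begin{equation}\label{nlw}
\Box u=u^p,\qquad \Box:=\partial_t^2-\Delta_x,\qquad (t,x)\in\R^{1+d}.
\end{equation}
The main example is the focusing cubic equation. Throughout,
\[
a:=\frac2{p-1}\in(0,1],\qquad n:=\frac{d-1}2 .
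\]
The scaling $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves \eqref{nlw}, and the critical Sobolev regularity is $\frac d2-a$.

\subsection{Blowup solutions}
Time translations and Lorentz boosts of the spatially constant blowup solution give the family
\[
u_{T,\beta}(t,x):=\big(a(a+1)(1-|\beta|^2)\big)^{a/2}\,(T-t+\beta\cdot x)^{-a},\qquad T>0,\quad|\beta|<1 .
\]
Each member is smooth and positive on the cone $\Gamma_T:=\{0\le t<T,\ |x|\le T-t\}$.

\subsection{The Cauchy problem}
Fix $T_0>0$, $|\beta_0|<1$ and $R_0>T_0$ with $R_0|\beta_0|<T_0$. Write $u[t]=(u(t),\partial_tu(t))$. We prescribe
\begin{equation}\label{data}
u[0]=u_{T_0,\beta_0}[0]+\mb f\quad\text{on the ball }\B_{R_0}
\end{equation}
and measure $\mb f=(f_1,f_2)$ in the Besov spaces
\[
\cB^s_{q,r}:=B^s_{q,r}\times B^{s-1}_{q,r},\qquad 2\le q\le\infty,\quad 1\le r\le\infty .
\]
On balls these are defined by restriction, and $\B:=\B_1$.

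A wave of amplitude $\lambda^{s-1/q}$ on a spherical shell of thickness $\lambda$ has size one in $\cB^s_{q,r}$. Focusing multiplies its amplitude by $\lambda^{-n}$. The result is comparable to the self-similar amplitude $\lambda^{-a}$ when $s$ equals
\[
s_q:=\frac{d-1}2-\frac2{p-1}+\frac1q .
\]
Thus $s_2$ is the scaling regularity and $s_\infty=s_2-\frac12$. We prove that $s_q$ is the threshold for stability.

\subsection{Related results}
Merle and Zaag \cite{MZ} proved stability of the ODE blowup for subconformal powers. Without symmetry, the superconformal case was treated by Donninger and Sch\"orkhuber \cite{DS} for $d=3$. Chatzikaleas and Donninger \cite{CD} then proved stability for $p=3$ and $d\in\{5,7,9,11,13\}$ in $H^{\frac{d+1}2}\times H^{\frac{d-1}2}$, with rate $(T-t)^{1/2}$. Ostermann \cite{Os} covered $\Box u=|u|^{p-1}u$ for all $d$ and $p>1$, in $H^k\times H^{k-1}$ with integer $k>\frac d2$. Kadar and Li \cite{KL} obtained local stability of the blowup surface at high regularity.

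For radial data the scaling regularity has been reached by means of Strichartz estimates, starting with Donninger \cite{Do}. See in particular Wallauch \cite{Wa} for the quintic equation in all dimensions $d\ge3$. Bringmann \cite{Br} went below that regularity for random radial perturbations when $d=3$ and $p=5$.

For $q>2$ our data generally lie outside the critical Sobolev space, so even local existence is not provided by the classical theory \cite{LS}. Rozendaal and Schippa \cite{RS} proved well-posedness results with $L^q$-based data in two dimensions, using local smoothing. We use weighted $L^2$ estimates with Morrey weights instead. Estimates of this type go back to Ruiz and Vega \cite{RV}; see also Koh and Seo \cite{KS}. Playing the density of a set against the decay $|t|^{-n}$ is also central in the work of Heo, Nazarov and Seeger \cite{HNS}. Nonlinear focusing of spherical pulses was studied by Carles and Rauch \cite{CR}. Our treatment of the symmetry modes follows \cite{DS,CD}.

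\section{The main result}

We work in a space $\cX(I)$ of functions on $I\times\R^d$, given in Definition \ref{defX}. It depends on $q$; for $(d,q)=(5,\infty)$ we use the space belonging to a large finite $q$. It contains all sufficiently smooth compactly supported functions. Its elements satisfy $u,\partial_tu\in C(I;L^2_{\rm loc})$ and $u^p\in L^1_{\rm loc}$.

\begin{definition}
A \emph{solution in $\Gamma_T$} is a distributional solution of \eqref{nlw} in the interior of $\Gamma_T$ which, for each $T'<T$, agrees for $t\le T'$ with an element of $\cX([0,T'])$. The \emph{blowup time} of the data \eqref{data} is the supremum of all $T\le R_0$ for which there is a solution in $\Gamma_T$ with these data.
\end{definition}

For a function $v$ on $\Gamma_T$ and $t=T-Te^{-\tau}$, put
\[
\cS_Tv(\tau):=\big((T-t)^av(t,(T-t)\,\cdot),\ (T-t)^{a+1}(\partial_tv)(t,(T-t)\,\cdot)\big).
\]
The profile $\mb U_\beta:=\cS_Tu_{T,\beta}$ depends neither on $\tau$ nor on $T$. We call its first component $U_\beta$.

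\begin{theorem}\label{main}
Let $2\le q\le\infty$, and suppose that $s>s_q$ or $(s,r)=(s_q,1)$. Let $0\le\gamma<a$ and $\gamma\le s-s_q$, the last inequality being strict if $(d,q)=(5,\infty)$. There are $\delta,C>0$ with the following property. If
\[
\eps:=\|\mb f\|_{\cB^s_{q,r}(\B_{R_0})}\le\delta,
\]
then the blowup time $T$ satisfies $|T-T_0|\le C\eps$, and \eqref{nlw}, \eqref{data} has a unique solution $u$ in $\Gamma_T$. Moreover, there is $\beta$ with $|\beta-\beta_0|\le C\eps$ such that
\begin{equation}\label{conv}
\|\cS_Tu(\tau)-\mb U_\beta\|_{\cB^s_{2,r}(\B)}\le C\eps e^{-\gamma\tau},\qquad\tau\ge0 .
\end{equation}
The left-hand side tends to zero as $\tau\to\infty$ also when $\gamma=0$.
\end{theorem}

The second theorem shows that these conditions are sharp. The perturbations in it are smooth, and their classical solutions blow up at a time $T<R_0$ with a limiting profile $\mb U_\beta$.

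\begin{theorem}\label{sharp}
Let $2\le q\le\infty$. There is $c>0$ such that the following statements hold.
\begin{enumerate}
\item[(i)] If $r>1$, there are perturbations tending to zero in $\cB^{s_q}_{q,r}$ for which $|\beta-\beta_0|\ge c$.
\item[(ii)] If $s<s_q$, there are perturbations tending to zero in $\cB^s_{q,r}$ for which
\[
\sup_{\tau\ge0}\ \inf_{|\beta'|<1}\|\cS_Tu(\tau)-\mb U_{\beta'}\|_{L^2(\B)\times L^2(\B)}\ge c .
\]
\item[(iii)] If $s\ge s_q$, the conclusion of Theorem \ref{main} is false for every $\gamma>s-s_q$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $q<\infty$ we have $B^s_{q,2}\subset W^{s,q}\subset B^s_{q,q}$, and $B^s_{\infty,\infty}$ is the H\"older--Zygmund space. Hence stability in these spaces holds exactly when $s>s_q$. As in \cite{CD}, stability includes closeness of $(T,\beta)$ to $(T_0,\beta_0)$.
\end{remark}

\begin{remark}
The choice $p=3$, $q=r=2$, $s=\frac{d+1}2$, $\gamma=\frac12$ gives the theorem of \cite{CD}. For the cubic equation in five dimensions, the results of \cite{CD,Os} require smallness in $H^3\times H^2$. Theorem \ref{main} requires only smallness in $C^{1,\alpha}\times C^{0,\alpha}$ for some $\alpha>0$. If $\alpha\le\frac12$, such data need not belong to the critical space $H^{3/2}\times H^{1/2}$.
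\end{remark}

\begin{remark}
The two theorems decide stability in every $\cB^s_{q,r}$ with $q\ge2$, except for $\cB^{s_\infty}_{\infty,1}$ when $d=5$. There the time integrals in Lemma \ref{kato} diverge logarithmically, and we leave this case open.
\end{remark}

\section{Formulation as a first-order system}

By scaling we take $T_0=1$. We write $\cS:=\cS_1$ and $\tau=-\log(1-t)$. The forced equation $\Box\psi=\psi^p+G$ in $\Gamma_1$ is equivalent to the following system for $\Psi=(\Psi_1,\Psi_2)=\cS\psi$:
\begin{equation}\label{sys}
\partial_\tau\Psi=\mb L_0\Psi+(0,\Psi_1^p)+\mb G,\qquad \mb G(\tau):=\big(0,(1-t)^{a+2}G(t,(1-t)\,\cdot)\big),
\end{equation}
where
\[
\mb L_0\Psi:=\big(\Psi_2-y\cdot\nabla\Psi_1-a\Psi_1,\ \Delta\Psi_1-y\cdot\nabla\Psi_2-(a+1)\Psi_2\big).
\]
For $\mb G=0$ each $\mb U_\beta$ is a static solution. The linearization at $\mb U_{\beta_0}$ is
\[
\mb L\Phi:=\mb L_0\Phi+(0,pU_{\beta_0}^{p-1}\Phi_1).
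\]
In the original variables it corresponds to
\begin{equation}\label{lin}
\Box v=Vv,\qquad V:=\frac{(a+1)(a+2)(1-|\beta_0|^2)}{(1-t+\beta_0\cdot x)^2}.
\end{equation}

We shall write $u=w+\psi$. The rough part $w$ carries the frequencies much larger than $(1-t)^{-1}$, for which $V$ is a small perturbation. The remainder $\psi$ solves \eqref{sys} with a forcing that is smooth in space.

\section{The linear free evolution in Morrey spaces}

Until Section \ref{last} we assume $(d,q)\ne(5,\infty)$. Then
\[
\mu:=1-\frac2q\in[0,1],\qquad \nu:=n-\mu>1,\qquad s_q=\frac{d-\mu}2-a\ge1 .
\]

\subsection{Norms and weights}
Let $\Lambda\ge1$ and let $I$ be an interval of length at most $\Lambda$ with left endpoint $0$. No constant below depends on $\Lambda$ or $I$. Set
\begin{gather*}
\|f\|_\cM:=\sup\rho^{-\mu/2}\|f\|_{L^2(\B_\rho(x))},\qquad
\|g\|_\cQ:=\sup\rho^{-\mu/2}\|g\|_{L^2(J\times\B_\rho(x))},\\
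\|u\|_\cK:=\sup\{\|hu\|_\cQ:\ \|h\|_{L^\infty\cM}\le1\}.
\end{gather*}
The first two suprema run over $x\in\R^d$, $0<\rho\le\Lambda$ and intervals $J\subset I$ with $|J|\le\rho$. Convolution in $x$ with an integrable kernel is bounded in all three norms. If $\hat f$ is supported in $|\xi|\lesssim1/L$ and $0<L\le\Lambda$, then
\begin{equation}\label{bern}
|f(x)|^2\lesssim L^{-d}\int|f(z)|^2\jp{(x-z)/L}^{-4d}dz\lesssim L^{\mu-d}\|f\|_\cM^2 .
\end{equation}

For $1\le L\le\Lambda$, call $v$ an \emph{$L$-weight} if $\|v\|_\cM\le1$ and either $L=1$ or $\hat v$ is supported in $|\xi|\le2/L$. A function of $(t,x)$ is an $L$-weight if it is one for almost every $t\in I$. We abbreviate
\[
D_L:=L^{1+\frac{\mu-d}2},\qquad
\Theta(y):=\begin{cases}y^{\frac\mu2+\nu-1},&y\le1,\\ y^{\frac1{2\nu}},&y\ge1.\end{cases}
\]

\subsection{Weighted estimates at unit frequency}
Let $W(t):=e^{it|D|}$ and fix $\chi\in C_c^\infty(\R^d\setminus\{0\})$. Let $\omega\in\mathbb S^{d-1}$ and $\Lambda^{-1}\le\theta\le1$. A symbol $\chi_\omega(\xi)=\chi(\xi)\zeta(\xi/|\xi|)$ is \emph{adapted to $(\omega,\theta)$} if $\zeta$ is supported within $O(\theta)$ of $\omega$ and its derivatives of order $j$ are $O(\theta^{-j})$. In particular, $\chi$ is adapted to $(\omega,1)$. The first lemma is a form of the kernel bound of Seeger, Sogge and Stein \cite{SSS}.

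\begin{lemma}\label{kernel}
Let $\ell:=\theta^{-1}(1+\theta^2|t|)$. For every $A$, the kernel $E_t$ of $W(t)\chi_\omega(D)$ satisfies
\[
|E_t(x)|\lesssim_A\theta^{2n}(1+\theta^2|t|)^{-n}\jp{\varphi(x)}^{-A}\jp{(x+t\omega)/\ell}^{-A}.
\]
Here $\varphi(x)=x\cdot\omega+t$ if $\theta^2|t|\le1$, and $\varphi(x)=|x|-|t|$ otherwise.
\end{lemma}

\begin{proof}
Let $\theta^2|t|\le1$. The symbol $e^{it(|\xi|-\omega\cdot\xi)}\chi_\omega(\xi)$ has support of measure $O(\theta^{2n})$. A derivative along $\omega$ costs $O(1)$ and a transverse derivative costs $O(\theta^{-1})$. Integration by parts gives the bound.

Otherwise put $\vartheta=|t|^{-1/2}$ and split $\chi_\omega$ into symbols adapted to $(\omega',\vartheta)$, with $\vartheta$-separated directions $\omega'$ within $O(\theta)$ of $\omega$. Apply the first case to each piece. The identity $|x|^2-t^2=|x+t\omega'|^2-2t(x\cdot\omega'+t)$ and the inequality $\ell\ge\theta|t|\ge\vartheta^{-1}$ give
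\[
\jp{|x|-|t|}\lesssim\jp{x\cdot\omega'+t}\jp{\vartheta(x+t\omega')}^2,\qquad
\jp{(x+t\omega)/\ell}\lesssim\jp{\vartheta(x+t\omega')}.
\]
Finally $\sum_{\omega'}\jp{\vartheta(x+t\omega')}^{-2d}\lesssim1$, because the points $\vartheta t\omega'$ are $1$-separated.
\end{proof}

\begin{lemma}\label{kato}
Let $v$ be an $L$-weight, $h$ a $1$-weight and $t_0\in I$. Then
\begin{align}
\|vW(t-t_0)\chi_\omega(D)f\|_{L^2(I\times\R^d)}&\lesssim D_L\Theta(\theta L)\|f\|_2,\label{K1}\\
\Big\|h\int_{t_0}^tW(t-t')\chi(D)(vg)(t')\,dt'\Big\|_{L^2(I\times\R^d)}&\lesssim L^{1/2}D_L\|g\|_{L^2(I\times\R^d)}.\label{K2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varphi$ be the signed distance to a hyperplane or a sphere. Its level sets meet a ball of radius $\ell$ in area $O(\ell^{2n})$, so
\begin{equation}\label{shell}
\int\jp{\varphi(x)}^{-2}\jp{(x-y)/\ell}^{-2d}dx\lesssim\ell^{2n}.
\end{equation}
For $1\le\ell\lesssim\Lambda$ and an $L$-weight $v$ it follows that
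\begin{equation}\label{shell2}
\int|v(x)|^2\jp{\varphi(x)}^{-2}\jp{(x-y)/\ell}^{-2d}dx\lesssim\ell^\mu/L .
\end{equation}
For $L=1$ this is the Morrey bound. For $L>1$ and $\ell\le L$, use $|v|^2\lesssim L^{\mu-d}$ and \eqref{shell}. For $\ell\ge L>1$, insert the first inequality of \eqref{bern} and integrate in $x$ by \eqref{shell} at scale $L$. This leaves $L^{-1}\int|v(z)|^2\jp{(z-y)/\ell}^{-2d}dz\lesssim \ell^\mu/L$.

By Cauchy--Schwarz, an operator whose kernel is bounded by $|v_1(x)E(x-y)v_2(y)|$ has squared $L^2$ norm at most
\begin{equation}\label{schur}
\sup_y\int|E(x-y)||v_1(x)|^2dx\ \cdot\ \sup_x\int|E(x-y)||v_2(y)|^2dy .
\end{equation}
Also $\|v\tilde\chi(D)\|_{2\to2}\lesssim L^{(\mu-d)/2}$ for $\tilde\chi\in C_c^\infty$. To see this, apply \eqref{bern} to $v$ if $L>1$, and to $\tilde\chi(D)f$ if $L=1$. For $L_i$-weights $v_i$ and $|t|\le\Lambda$ we conclude that
\begin{equation}\label{disp}
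\|v_1W(t)\chi_\omega(D)v_2\|_{2\to2}\lesssim\min\Big\{(L_1L_2)^{\frac{\mu-d}2},\ (L_1L_2)^{-\frac12}\theta^{2n-\mu}(1+\theta^2|t|)^{-\nu}\Big\}.
\end{equation}

By $TT^*$ and Young's inequality, the squared constant in \eqref{K1} is at most the time integral of the right-hand side with $L_1=L_2=L$. The second entry alone gives
\[
L^{-1}\theta^{2n-\mu-2}=D_L^2(\theta L)^{\mu+2\nu-2}.
\]
That entry is also at most $L^{-1}\theta^\mu|t|^{-\nu}$. Since $\int_0^\infty\min\{A,Bt^{-\nu}\}dt\simeq A(B/A)^{1/\nu}$, we obtain the further bound $D_L^2(\theta L)^{\mu/\nu}$. This proves \eqref{K1}. For \eqref{K2} take $L_1=\theta=1$ and $L_2=L$. The integral of \eqref{disp} is then $O(D_LL^{\mu/(2\nu)})$.
\end{proof}

A wave issuing from a ball of radius $\rho$ has, at distance $R$, an effective angular width $\rho/R$. The next lemma turns this into the gain needed to propagate Morrey norms.

\begin{lemma}\label{far}
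Let $1\le\rho\le R\le\Lambda$ and $t_0\in I$. Let $I_R$ be the set of $t\in I$ with $R\le|t-t_0|\le2R$, the lower bound being dropped if $R=\rho$. If $f$ is supported in $\B_\rho(x_0)$ and $v$ is an $L$-weight, then
\[
\|\jp{(x-x_0)/R}^d\,vW(t-t_0)\chi(D)f\|_{L^2(I_R\times\R^d)}\lesssim D_L\Theta(\rho L/R)\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Translate so that $(t_0,x_0)=0$, and let $\theta=\max\{\rho/R,1/\rho\}$. Split $\chi=\sum_\omega\chi_\omega$ into adapted symbols with $\theta$-separated directions, and put $f_\omega=\chi_\omega(D)f$. For $t\in I_R$ we have $\sum_\omega\jp{(x+t\omega)/(\theta R)}^{-2d}\lesssim1$ and $\jp{x/R}\lesssim\jp{(x+t\omega)/(\theta R)}$. Therefore
\begin{equation}\label{sq}
\jp{x/R}^{2d}|W(t)\chi(D)f|^2\lesssim\sum_\omega\jp{(x+t\omega)/(\theta R)}^{4d}|W(t)f_\omega|^2 .
\end{equation}
Note that $\rho\theta\ge1$ and $\|(\rho^{-1}\partial_\xi)^\alpha\hat f\|_2\lesssim\|f\|_2$.

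\emph{Case 1: $R\le\rho^2$.} Here $\theta R=\rho$. In Fourier variables, conjugating multiplication by $(x+t\omega)/\rho$ with $W(t)$ gives
\[
\frac i\rho\nabla_\xi-\frac tR\cdot\frac{\xi/|\xi|-\omega}\theta .
\]
Hence, for $|\alpha|\le2d$,
\[
\Big(\frac{x+t\omega}\rho\Big)^\alpha W(t)f_\omega=\sum_{j\le|\alpha|}(t/R)^jW(t)f_{\omega,\alpha,j},\qquad
|\hat f_{\omega,\alpha,j}|\lesssim1_{\operatorname{supp}\chi_\omega}\sum_{|\alpha'|\le2d}|(\rho^{-1}\partial_\xi)^{\alpha'}\hat f|,
\]
with $f_{\omega,\alpha,j}$ independent of $t$. Apply \eqref{K1} to each term, with an adapted symbol $\tilde\chi_\omega$ equal to one on $\operatorname{supp}\chi_\omega$. The supports have bounded overlap, so the squares can be summed.

\emph{Case 2: $\rho^2<R<\rho L$.} Then $1<R<L^2$. Plancherel's theorem gives $\|\jp{x/R}^dW(t)\chi(D)f\|_2\lesssim\|f\|_2$ on $I_R$, and $R^{1/2}\|v\|_\infty\lesssim D_L$.

\emph{Case 3: $R>\rho^2$ and $R\ge\rho L$.} Now $\theta=1/\rho$ and $\ell\simeq\theta R\ge\rho$ in Lemma \ref{kernel}. The functions $\tilde f_\omega=\jp{y/\rho}^{3d}f_\omega$ satisfy $\sum_\omega\|\tilde f_\omega\|_2^2\lesssim\|f\|_2^2$. Let $E_t$ be the kernel of $W(t)\tilde\chi_\omega(D)$. Then
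\[
\jp{(x+t\omega)/(\theta R)}^{2d}E_t(x-y)\jp{y/\rho}^{-2d}
\]
obeys the bound of Lemma \ref{kernel} at the point $x-y$. Use \eqref{schur} with $v_1=v$ and $v_2=\jp{y/\rho}^{-d}$, together with \eqref{shell} and \eqref{shell2}. The term $\omega$ in \eqref{sq}, integrated against $|v|^2$ over $I_R\times\R^d$, is at most a constant times $\|\tilde f_\omega\|_2^2$ times
\[
R\cdot R^{-n}(R/\rho)^\mu L^{-1}\cdot R^{-n}\rho^{2n}=\frac{\rho^2}R\,D_L^2\,\Theta(\rho L/R)^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{unit}
Let $v$ be an $L$-weight and
\[
u(t)=W(t)\chi(D)f+\int_0^tW(t-t')\chi(D)(H+vg)(t')\,dt' .
\]
Then
\[
\|u\|_{L^\infty\cM}+\|u\|_\cK\lesssim\Lambda^{n\mu}\|f\|_q+\|H\|_{L^1L^2}+L^{1/2}D_L\|g\|_\cQ .
\]
\end{prop}

\begin{proof}
By \eqref{bern}, the bound on unit balls controls $\|u\|_\infty$, and this controls all radii $\rho\le1$ in both norms. So let $\rho\ge1$. The term $H$ is handled by unitarity, \eqref{K1} and Minkowski's inequality. We may thus assume $H=0$.

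\emph{The $\cM$ norm of the free term.} We claim that
\[
\|W(t)\chi(D)f\|_{L^2(\B_\rho(x_0))}\lesssim(\rho\Lambda^{2n})^{\frac12-\frac1q}\|f\|_q .
\]
This is clear for $q=2$, so by interpolation it suffices to take $q=\infty$. The part of $f$ in the shell $\{||x-x_0|-t|\le2\rho\}$ has $L^2$ norm $O((\rho\Lambda^{2n})^{1/2}\|f\|_\infty)$. By Lemma \ref{kernel}, the rest contributes $O(\Lambda^n\rho^{-d}\|f\|_\infty)$ pointwise on the ball.

\emph{The $\cM$ norm of the Duhamel term.} Test its value at $t_0$ against a unit vector of $L^2(\B_\rho(x_0))$. Split the time integral into the sets $I_R$ with $R=2^j\rho\le\Lambda$. We have $\|\jp{(x-x_0)/R}^{-d}g\|_{L^2(I_R\times\R^d)}\lesssim R^{\mu/2}\|g\|_\cQ$. Lemma \ref{far} therefore bounds the pairing by a constant times
\[
\rho^{\mu/2}D_L\|g\|_\cQ\sum_{j\ge0}2^{j\mu/2}\Theta(2^{-j}L).
\]
Since $\mu\le1<\nu$, the sum is at most
\[
\sum_{2^j\le L}2^{j/2}(2^{-j}L)^{\frac1{2\nu}}+L^{\mu/2}\sum_{2^j>L}(2^{-j}L)^{\nu-1}\lesssim L^{1/2}.
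\]

\emph{The $\cK$ norm.} Fix a $1$-weight $h$ and a cylinder $J\times\B_\rho(x_0)$ with $|J|\le\rho$. Restart Duhamel's formula at the left endpoint $t_0$ of $J$, and put $B=\|u\|_{L^\infty\cM}+L^{1/2}D_L\|g\|_\cQ$. Split $u(t_0)$ and $g$ into their parts inside and outside $\B_{4\rho}(x_0)$. By \eqref{K1} and \eqref{K2}, the inner parts contribute $O(\rho^{\mu/2}B)$ to the $L^2$ norm of $hu$ on the cylinder.

For the outer parts, the kernel is $O(|x|^{-A})$ when $|x|\ge3\rho\ge3|t|$. Moreover, $\|v(t)\|_{L^2(\B_\rho(y))}\lesssim\rho^{d/2}L^{(\mu-d)/2}$ for every $y$. The $L^1$ norms of $u(t_0)$ on $\B_\rho(y)$ and of $vg$ on $J\times\B_\rho(y)$ are thus $O(\rho^dB)$. Hence the outer parts contribute $O(\rho^{-1}B)$ pointwise on the cylinder. This suffices, because $h$ has $L^2$ norm at most $\rho^{(1+\mu)/2}$ there.
\end{proof}

\subsection{The solution space}
From now on $\Lambda=1$. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections. For $N\ge2$ their symbols are supported in $N/2\le|\xi|\le2N$. We write $\Box^{-1}H$ for the solution of $\Box u=H$ with $u[0]=0$.

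\begin{definition}\label{defX}
For a compact interval $I$, let $X_N$ be the space of $u\in C^1(I\times\R^d)$ with spatial Fourier support in $|\xi|\le2N$ and finite norm
\[
\|u\|_{X_N}:=N^{s_q}\|u\|_{L^\infty\cM}+N^{s_q-1}\|\partial_tu\|_{L^\infty\cM}+N^{\frac12-a}\|u\|_\cK .
\]
The space $\cX(I)$ is defined by the norm $\|u\|_\cX:=\sum_N\|P_Nu\|_{X_N}$.
\end{definition}

Membership in $\cX$ is preserved by dilations. By \eqref{bern} and $\|u\|_\cK\le\|u\|_\infty$,
\begin{equation}\label{infty}
N^{-s_q}\|u\|_{X_N}\lesssim\|u\|_\infty+N^{-1}\|\partial_tu\|_\infty\lesssim N^a\|u\|_{X_N}.
\end{equation}

\begin{cor}
Let $0\in I\subset[0,1]$ and $N\ge2$. Let $w^0$ be the free wave with data $\mb f$, and let $v$ have Fourier support in $|\xi|\le2M$, where $M\ge1$. Then
\begin{align}
\|P_Nw^0\|_{X_N}&\lesssim N^{s_q}\|P_Nf_1\|_q+N^{s_q-1}\|P_Nf_2\|_q,\label{D0}\\
\|\Box^{-1}P_NH\|_{X_N}&\lesssim N^{s_q+\frac\mu2-1}\|H\|_{L^1L^2},\label{D1}\\
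\|\Box^{-1}P_N(vg)\|_{X_N}&\lesssim N^{s_q}M^{s_q+a-\frac32}\|v\|_{L^\infty\cM}\|g\|_\cQ .\label{D2}
\end{align}
The same bounds hold with $N^m|D|^{-m}P_N$ in place of $P_N$, for fixed $m$. Estimate \eqref{D2} also holds for $P_1$.
\end{cor}

\begin{proof}
Write $u(t,x)=\tilde u(Nt,Nx)$ and measure $\tilde u$ with $\Lambda=N$. The $\cM$, $\cQ$ and $\cK$ norms of $u$ equal those of $\tilde u$ multiplied by $N^{-s_q-a}$, $N^{-s_q-a-1/2}$ and $N^{-1/2}$, respectively. Apply Proposition \ref{unit} and its complex conjugate with $L=\max\{N/M,1\}$. Since $L^{1/2}D_L=L^{3/2-a-s_q}$, this gives the three bounds, with $\min\{M,N\}$ in place of $M$. The exponent $s_q+a-\frac32$ is positive, so \eqref{D2} follows.

For $N=1$ the propagators have uniformly Schwartz kernels. By \eqref{infty}, the left side of \eqref{D2} is then at most a constant times $\sup_y\|vg\|_{L^1(I\times\B_1(y))}\le\|v\|_{L^\infty\cM}\|g\|_\cQ$.
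\end{proof}

\section{Spectral analysis}

Let $k>\frac d2$ be an integer and $\cH=\cH^k:=H^k(\B)\times H^{k-1}(\B)$, with norm $\|\cdot\|$. We use the following result of Ostermann \cite[Theorem 2.1]{Os}. The closure of $\mb L_0$, initially defined on $C^\infty(\overline\B)^2$, generates a strongly continuous semigroup on $\cH$ whose norm is $O(e^{-\gamma'\tau})$ for every $\gamma'<a$.

The spectral results of \cite{CD,Os} concern small boosts, so we include a proof for arbitrary $\beta_0$. Lorentz transformations were used for a similar purpose in \cite{GLM}. Put
\[
\mb g:=\partial_Tu_{T,\beta_0}[0]\big|_{T=1},\qquad \mb D(\beta):=D_\beta\mb U_\beta:\R^d\to\cH .
\]

\begin{prop}\label{spec}
The operator $\mb L$ generates a strongly continuous semigroup $\mb S$ on $\cH$. There are bounded projections $\mb P$ onto $\R\mb g$ and $\mb Q$ onto the $d$-dimensional space $\operatorname{rg}\mb D(\beta_0)$ which commute with $\mb S$ and satisfy $\mb{PQ}=\mb{QP}=0$. For every $\gamma'<a$,
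\[
\mb S(\tau)\mb P=e^\tau\mb P,\qquad\mb S(\tau)\mb Q=\mb Q,\qquad\|\mb S(\tau)(1-\mb P-\mb Q)\|\lesssim e^{-\gamma'\tau}.
\]
\end{prop}

\begin{proof}
Since $\mb L-\mb L_0$ is compact, $\mb S$ exists and has essential growth bound at most $-a$. Thus the spectrum in $\operatorname{Re}\lambda\ge-\gamma'$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $\mb S(\tau)=O(e^{-\gamma'\tau})$ on the complementary spectral subspace \cite[Sections IV.2 and V.3]{EN}. It remains to find the generalized eigenfunctions with $\operatorname{Re}\lambda>-a$.

They are smooth. Indeed, the preceding facts also hold on $\cH^{k'}$ for $k'>k$, and the resolvents agree there. Each Riesz projection therefore maps the dense subspace $\cH^{k'}$ to itself. Having finite rank, it has range in $\cH^{k'}$.

A generalized eigenfunction gives a solution $v\neq0$ of \eqref{lin} on $\{|x|\le1-t,\ t<1\}$ such that $e^{-\lambda\tau}\cS v$ is a polynomial in $\tau$ with smooth coefficients. The fields $Y_j=\partial_j+\beta_{0,j}\partial_t$ annihilate $V$. Hence $Y^\alpha v$ is a solution of the same kind, with exponent $\lambda+|\alpha|$. If it is nonzero, its leading coefficient in $\tau$ is an eigenfunction. So $Y^\alpha v=0$ for all large $|\alpha|$.

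Choose Lorentz coordinates $(t',x')$ centered at $(1,0)$, with $t'$ a positive multiple of $1-t+\beta_0\cdot x$. The cone becomes $|x'|\le t'$, the $Y_j$ span the derivatives in $x'$, and
\[
\partial_{t'}^2v-\Delta_{x'}v=(a+1)(a+2)(t')^{-2}v .
\]
Thus $v$ is a polynomial in $x'$, say of degree $j$. Its top coefficients solve the Euler equation with solutions $(t')^{-a-1}$ and $(t')^{a+2}$. Each monomial of $v$ is annihilated by a power of $t'\partial_{t'}+x'\cdot\nabla_{x'}+a+\lambda$. Consequently $\lambda=1-j$ or $\lambda=-2a-2-j$.

As $\operatorname{Re}\lambda>-1$, we get $j\le1$. Then $\Delta_{x'}v=0$, and all coefficients solve the Euler equation. So either $\lambda=1$ and $v$ is a multiple of $(t')^{-a-1}$, or $\lambda=0$ and $v$ is a combination of the $x'_i(t')^{-a-1}$. These spaces are spanned by $\partial_Tu_{T,\beta}$ and by the $d$ linearly independent functions $\partial_{\beta_i}u_{T,\beta}$, taken at $(T,\beta)=(1,\beta_0)$.
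\end{proof}

\section{Non-linear estimates}

Fix $s,r,\gamma$ as in Theorem \ref{main} and an even integer $m>s+1$. Let $0\in I\subset[0,1]$ and
\[
\kappa(y):=y^{s_q}\min\{1,y^{-m}\},\qquad J_\lambda:=\{t:\lambda/2\le1-t\le\lambda\}.
\]

\begin{lemma}\label{prod}
Let $1\le j\le p$, $N_1\ge\dots\ge N_j$, $\|v_i\|_{X_{N_i}}\le1$ and $H=Bv_1\cdots v_j$. If $j=p$, let $B=1$. If $j<p$, assume that $v_i=0$ for $1-t<1/N_i$ and that
\[
|\partial_x^\alpha B|\le(1-t)^{-a(p-j)-|\alpha|}1_{\{|x|\le2(1-t)\}},\qquad|\alpha|\le m .
\]
\begin{enumerate}
\item[(a)] If $j\ge2$, then $\|\Box^{-1}P_N(1_JH)\|_{X_N}\lesssim\kappa(N/N_1)$ for every time interval $J\subset I$.
\item[(b)] If $j=1$ and $N\ge K\ge2$, then $\|\Box^{-1}P_N(1_{\{1-t\ge K/(2N)\}}H)\|_{X_N}\lesssim K^{-1/2}\kappa(N/N_1)$.
\item[(c)] If $1/N_j\le\lambda\le1$, then $\sup_y\|H\|_{L^1(J_\lambda\times\B_\lambda(y))}\lesssim\lambda^{d-1-a}(\lambda N_1)^{-s_q}$.
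\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge2$ write $H=v_2g$, where $g$ is the product of the other factors, restricted to $1-t\ge1/N_j$ if $j<p$. We claim that
\begin{equation}\label{gbound}
\|g\|_\cQ\lesssim N_1^{-s_q}N_2^{\frac32-a}.
\end{equation}
Note that $a(p-2)=2-a$. If $j\ge3$, we use the factor of \emph{highest} frequency as a weight:
\[
\|v_1v_3\|_\cQ\le\|v_1\|_{L^\infty\cM}\|v_3\|_\cK\le N_1^{-s_q}N_3^{a-\frac12}.
\]
By \eqref{infty}, the product of the remaining factors is $O(N_3^{a(p-3)})$. This gives \eqref{gbound}, even with $N_3$ in place of $N_2$. If $j=2$, use instead $\|(1-t)^{a-2}\|_{L^2(1-t\ge1/N_2)}\lesssim N_2^{3/2-a}$.

Now \eqref{D2} with $v=v_2$ and $M=N_2$ proves (a) with $(N/N_1)^{s_q}$ in place of $\kappa(N/N_1)$. For $j=1$ we have
\begin{equation}\label{j1}
\|H(t)\|_2\lesssim N_1^{-s_q}(1-t)^{\frac\mu2-2}.
\end{equation}
Thus \eqref{D1} gives the bound $K^{\mu/2-1}(N/N_1)^{s_q}$ in (b), and $\frac\mu2-1\le-\frac12$.

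If $N>N_1$, write $P_NH=|D|^{-m}P_N(-\Delta)^{m/2}H$ and use Leibniz' rule. Each derivative costs $O(N_1)$, since $(1-t)^{-1}\le N_1$ on the support when $j<p$. The bounds just proved use no derivatives of $B$. They apply to every resulting term and yield the extra factor $(N_1/N)^m$.

For $j=1$, (c) follows from \eqref{j1} and Cauchy--Schwarz. For $j\ge2$, the $L^1$ norm is at most
\[
\lambda^{\frac12+\mu}\|v_2\|_{L^\infty\cM}\|g\|_\cQ\lesssim\lambda^{\frac12+\mu}N_1^{-s_q}N_2^{\frac32-a-s_q}.
\]
The exponent of $N_2$ is negative and $N_2\ge1/\lambda$, which gives (c).
\end{proof}

For $j=p$ the last display also holds on $I\times\B_1(y)$, with $\lambda=1$. So the Littlewood--Paley expansion of a product of $p$ elements of $\cX$ converges absolutely in $L^1_{\rm loc}$. Summing (a) gives
\begin{equation}\label{alg}
\|\Box^{-1}(u_1\cdots u_p)\|_\cX\lesssim\|u_1\|_\cX\cdots\|u_p\|_\cX .
\end{equation}

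\begin{lemma}\label{uniq}
Two solutions in $\Gamma_T$ with the same data coincide. If $\cS_Tu\to\mb U_\beta$ in $L^2(\B)\times L^2(\B)$, then $u$ does not extend to a solution in $\Gamma_{T_1}$ for any $T_1>T$.
\end{lemma}

\begin{proof}
Let $u\in\cX([0,T'])$, $t_1<T'$, and let $\lambda\le1$ be dyadic. Consider $u^\lambda(t,x)=\lambda^au(t_1+\lambda t,\lambda x)$ for $0\le t\le\min\{1,(T'-t_1)/\lambda\}$. Use scaling for the frequencies $N>1/\lambda$ and \eqref{infty} for the others. In the $\cK$ norm one may first restrict $h$ to the cylinder under consideration. This gives
\begin{equation}\label{small}
\|u^\lambda\|_\cX\lesssim\sum_N\min\{1,\lambda N\}^a\|P_Nu\|_{X_N}\longrightarrow0\qquad(\lambda\to0),
\end{equation}
uniformly in $t_1$.

Suppose that two solutions $u,\tilde u$ have the same data at time $t_1$ in the cone. Put
\[
\mathcal Tz:=\Box^{-1}\Big(z\sum_{i=0}^{p-1}(u^\lambda)^i(\tilde u^\lambda)^{p-1-i}\Big).
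\]
By \eqref{alg}, $\mathcal T$ has norm at most $\frac12$ on $\cX$ when $\lambda$ is small. For $z=u^\lambda-\tilde u^\lambda$, finite speed of propagation gives $\mathcal T^iz=z$ in the rescaled cone for all $i$. Hence $z=0$ there. Finitely many such steps reach any $T'<T$.

If $u$ extended, we could apply \eqref{small} with $T'=T$ and $t_1=T-\lambda$. The first component of $\cS_Tu$ would then tend to zero in $L^2(\B)$ along a sequence of times, although $U_\beta>0$.
\end{proof}

\section{The modulation equation}

Fix $k>m+\frac d2$ in the definition of $\cH$, and let $I=[0,1]$. Write $\|\mb f\|_*$ for the norm in $\cB^{s_q}_{q,1}(\R^d)$, and set
\[
\mathcal Y:=\{\Psi\in C([0,\infty);\cH):\ \sup_\tau\|\Psi(\tau)-\mb U_{\beta_0}\|\le1\}.
\]

\subsection{The rough part}
Let $\mathcal E$ be an extension operator from $\B$ which is bounded on $H^k$ and $H^{k-1}$ and produces functions supported in $\B_2$. For $\Psi\in\mathcal Y$ put
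\[
b(t,x):=(1-t)^{-a}(\mathcal E\Psi_1(\tau))\Big(\frac x{1-t}\Big).
\]
Up to a constant, $B=b^{p-j}$ satisfies the hypothesis of Lemma \ref{prod}.

Let $\eta$ be smooth, zero on $(-\infty,\frac12]$ and one on $[1,\infty)$. For a large dyadic $K$ put $\eta_N(t):=\eta(N(1-t)/K)$. This vanishes on $I$ if $N<K$. With $w^0$ the free wave with data $\mb f$, we solve
\begin{equation}\label{rough}
\begin{gathered}
w_N=P_Nw^0+\Box^{-1}P_N\big(1_{\{1-t\ge K/(2N)\}}F\big),\qquad N\ge K,\\
w:=\sum_{N\ge K}\eta_Nw_N,\qquad F:=(b+w)^p-b^p .
\end{gathered}
\end{equation}
Then $w[0]=P_{\ge K}\mb f$. The part of $F$ which is not absorbed by $w$ is
\begin{equation}\label{G}
G:=F-\Box w=\sum_{N\ge1}(1-\eta_N)P_NF-\sum_{N\ge K}(2\eta_N'\partial_tw_N+\eta_N''w_N).
\end{equation}
Let $\mb G=\mb G(\mb f,\Psi)$ be the corresponding forcing in \eqref{sys}.

\begin{lemma}\label{roughlem}
Fix $K$ large and let $\eps$ be small. For $\|\mb f\|_*\le\eps$ and $\Psi\in\mathcal Y$, the system \eqref{rough} has a solution with $\sum_N\|w_N\|_{X_N}\lesssim\eps$. It satisfies $\|\mb G\|_{L^1\cH}\lesssim\eps$ and
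\begin{gather}
\|\mb G(\mb f,\Psi)-\mb G(\mb f',\Psi')\|_{L^1\cH}\lesssim\|\mb f-\mb f'\|_*+\eps\|\Psi-\Psi'\|_{L^\infty\cH},\label{Glip}\\
\|\cS w(\tau)\|_{\cB^s_{2,r}(\B)}+\int_\tau^\infty\|\mb G\|\,d\tau'\lesssim e^{-(s-s_q)\tau}\|\mb f\|_{\cB^s_{q,r}}.\label{wdec}
\end{gather}
For $(s,r)=(s_q,1)$ the left side of \eqref{wdec} tends to zero.
\end{lemma}

\begin{proof}
Expand $F=\sum_{j\ge1}\binom pjb^{p-j}w^j$. We have $\|\eta_Nw_N\|_{X_N}\lesssim c_N:=\|w_N\|_{X_N}$. By \eqref{D0} and Lemma \ref{prod}(a),(b), the right side of \eqref{rough} maps a ball $\sum c_N\le C\eps$ to itself, with Lipschitz constant $O(K^{-1/2}+\eps)$. These constants do not depend on $K$. The contraction principle gives a solution. By multilinearity, the difference of two solutions is bounded in $\ell^1(X_N)$ by the right side of \eqref{Glip}. Moreover,
\begin{equation}\label{env}
\|w_N-P_Nw^0\|_{X_N}\le C(K^{-1/2}+\eps)\sum_M\kappa(N/M)c_M .
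\end{equation}
For $0<s'<m$, convolution with $\kappa$ is bounded in the norm $\|N^{s'-s_q}c_N\|_{\ell^r}$. Iterating \eqref{env}, with a remainder that tends to zero in $\ell^1$, we obtain
\begin{equation}\label{pers}
\|N^{s-s_q}c_N\|_{\ell^r}\lesssim\|\mb f\|_{\cB^s_{q,r}},\qquad\sum_NN^ac_N\lesssim\|\mb f\|_{\cB^{s_q+a}_{q,1}} .
\end{equation}

From here on constants may depend on $K$. Let $\lambda\le1$ be dyadic and $t\in J_\lambda$. The first sum in \eqref{G} equals $P_{\le K/(2\lambda)}F+(1-\eta_{K/\lambda})P_{K/\lambda}F$. The second has only the term $N=K/\lambda$. Only frequencies $N\ge1/\lambda$ occur in $w(t)$. By Lemma \ref{prod}(c) and \eqref{infty},
\begin{align*}
\lambda^{a+1+|\alpha|}\int_{J_\lambda}\|\partial_x^\alpha G\|_{L^\infty(\B_\lambda)}dt
&\lesssim_\alpha\lambda^{a+1-d}\sup_y\|F\|_{L^1(J_\lambda\times\B_\lambda(y))}+c_{K/\lambda}\\
&\lesssim\sum_{N\ge1/\lambda}(\lambda N)^{-s_q}c_N .
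\end{align*}
Since $d\tau=dt/(1-t)$, summation over $\lambda$ gives $\int_\tau^\infty\|\mb G\|\lesssim\sum_{N\gtrsim e^\tau}c_N$. The same computation for differences proves \eqref{Glip}.

Finally, multiply $\cS(\eta_Nw_N)(\tau)$ by a fixed Schwartz function which is positive on $\overline\B$ and has Fourier support in $|\xi|\le\frac14$. The product vanishes unless $N':=Ne^{-\tau}\ge1$, and its Fourier support lies in $|\xi|\simeq N'$. By the Morrey bound, its two components have $L^2$ norms $O((N')^{-s_q}c_N)$ and $O((N')^{1-s_q}c_N)$. Hence
\[
\|\cS w(\tau)\|_{\cB^s_{2,r}(\B)}\lesssim\|(Ne^{-\tau})^{s-s_q}c_N\|_{\ell^r(N\ge e^\tau)} .
\]
Together with \eqref{pers}, this proves the remaining claims.
\end{proof}

\subsection{The Lorentz symmetry instability}
At the endpoint $s=s_q$ the forcing is merely integrable. We therefore let the boost depend on time.

\begin{lemma}\label{mod}
Let $e:=\|\mb h\|+\|\mb G\|_{L^1\cH}$ be small. There are $c\in\R$, $\beta_\infty\in\B$ and a solution $\Psi\in\mathcal Y$ of \eqref{sys} with
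\[
\Psi(0)=\mb U_{\beta_0}+\mb h-c\mb g,\qquad\|\Psi-\mb U_{\beta_0}\|_{L^\infty\cH}\lesssim e,\qquad\Psi(\tau)\to\mb U_{\beta_\infty}\ \text{in }\cH .
\]
The map $(\mb h,\mb G)\mapsto(\Psi,c)$ is Lipschitz into $L^\infty\cH\times\R$. Furthermore,
\begin{gather}
c\mb g=\mb{Ph}+O(\|\mb G\|_{L^1\cH}+e^2),\qquad
\mb D(\beta_0)(\beta_\infty-\beta_0)=\mb{Qh}+\int_0^\infty\mb{QG}\,d\tau+O(e^2),\label{param}\\
\|\Psi(\tau)-\mb U_{\beta_\infty}\|\lesssim e^{-\gamma\tau}\Big(\|\mb h\|+\sup_{\sigma\ge0}e^{\gamma\sigma}\int_\sigma^\infty\|\mb G\|\Big).\label{psidec}
\end{gather}
\end{lemma}

\begin{proof}
For $\beta$ near $\beta_0$ the map $\mb{QD}(\beta):\R^d\to\operatorname{rg}\mb Q$ is invertible. Put $\mb A(\beta):=(\mb{QD}(\beta))^{-1}\mb Q$. By the inverse function theorem there is $\beta_*$, depending smoothly on $\mb h$, such that $\Phi_*:=\mb U_{\beta_0}+\mb h-\mb U_{\beta_*}$ satisfies $\mb Q\Phi_*=0$. We seek $\Psi=\mb U_{\beta(\tau)}+\Phi(\tau)$. Set
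\[
\mb R:=\mb G+\big(0,(U_\beta+\Phi_1)^p-U_\beta^p-pU_{\beta_0}^{p-1}\Phi_1\big),\qquad
\tilde{\mb R}:=\mb R-\mb D(\beta)\mb A(\beta)\mb R,
\]
so that $\mb Q\tilde{\mb R}=0$. Consider the system
\begin{align*}
\beta(\tau)&=\beta_*+\int_0^\tau\mb A(\beta)\mb R\,d\sigma,\\
\Phi(\tau)&=\mb S(\tau)(1-\mb P)\Phi_*+\int_0^\tau\mb S(\tau-\sigma)(1-\mb P)\tilde{\mb R}\,d\sigma-\int_\tau^\infty e^{\tau-\sigma}\mb P\tilde{\mb R}\,d\sigma .
\end{align*}
Since $H^k(\B)$ is an algebra, $\|\mb R-\mb G\|\lesssim(|\beta-\beta_0|+\|\Phi\|)\|\Phi\|$, with the corresponding bound for differences. By Proposition \ref{spec}, the system defines a contraction on the continuous pairs with
\[
\|\beta-\beta_0\|_{L^\infty}+\|\Phi\|_{L^\infty\cH}+\|\Phi\|_{L^1\cH}\le Ce .
\]
Its fixed point is Lipschitz in $(\mb h,\mb G)$. It yields a mild, hence distributional, solution of \eqref{sys} with
\[
c\mb g=\mb P\Phi_*+\int_0^\infty e^{-\sigma}\mb P\tilde{\mb R}\,d\sigma .
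\]
Integrability of $\mb R$ implies that $\Phi\to0$ and that $\beta$ has a limit $\beta_\infty$. Formula \eqref{param} follows from $\|\mb R-\mb G\|_{L^1\cH}\lesssim e^2$ and $\mb{PD}(\beta_0)=0$.

For $\gamma=0$, \eqref{psidec} is already proved. For $0<\gamma<\gamma'<a$ we have
\[
\|\Phi(\tau)\|\lesssim e^{-\gamma'\tau}\|\mb h\|+\int_0^\infty e^{-\gamma'|\tau-\sigma|}\big(\|\mb R-\mb G\|+\|\mb G\|\big)(\sigma)\,d\sigma ,
\]
and $\|\mb R-\mb G\|$ is at most a small multiple of $\|\Phi\|$. Multiply by $\min\{e^{\gamma\tau},M\}$, take the supremum, absorb this term and let $M\to\infty$. This bounds $\Phi$. To finish, use $|\beta(\tau)-\beta_\infty|\lesssim\int_\tau^\infty(\|\Phi\|+\|\mb G\|)$.
\end{proof}

\subsection{The time translation instability}
We now couple the two parts and remove the correction $c\mb g$ by varying $T$.

\begin{prop}\label{couple}
Let $\eps$ be small. Let $T\mapsto\mb f_T$ be a continuous map from $[\frac12,2]$ to $\cB^{s_q}_{q,1}(\R^d)$ with $\|\mb f_T\|_*\le\eps$. For some $T=1+O(\eps)$ there is a solution $u=\psi+w$ in $\Gamma_1$ with
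\[
u[0]=u_{1/T,\beta_0}[0]+\mb f_T .
\]
Here $w$ and $\mb G$ are given by Lemma \ref{roughlem} for $(\mb f_T,\Psi)$, while $\Psi=\cS\psi$ is given by Lemma \ref{mod} with $c=0$ and
\[
\mb h=u_{1/T,\beta_0}[0]-\mb U_{\beta_0}+P_{<K}\mb f_T .
\]
\end{prop}

\begin{proof}
Let $|T-1|\le C_1\eps$ and define $\mb h$ as stated. Then $\mb h=(1-T)\mb g+O(\eps+|T-1|^2)$. Send $\Psi\in\mathcal Y$ first to $\mb G(\mb f_T,\Psi)$ and then to the solution of Lemma \ref{mod}. By \eqref{Glip}, this is a contraction of $\mathcal Y$. Its fixed point, and hence $c$, is continuous in $T$. By \eqref{param},
\[
c=1-T+O(\eps+|T-1|^2),
\]
with a constant independent of $C_1$. For $C_1$ large and $\eps$ small, $c$ changes sign on the interval. Choose $T$ to be a zero.

In the cone we have $b=\psi$, so
\[
\Box(\psi+w)=\psi^p+G+\Box w=\psi^p+F=(\psi+w)^p .
\]
The initial data are as claimed. Finally $w\in\cX([0,1])$, and $b\in CH^k\cap C^1H^{k-1}$ on $[0,T']$ for each $T'<1$. By \eqref{infty}, $b+w\in\cX([0,T'])$.
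\end{proof}

\section{Proof of the main theorems}\label{last}

Put $\mb f^T:=(T^af_1(T\cdot),T^{a+1}f_2(T\cdot))$ and $u^T(t,x):=T^au(Tt,Tx)$. Then $u$ has data $u_{1,\beta_0}[0]+\mb f$ if and only if $u^T$ has data $u_{1/T,\beta_0}[0]+\mb f^T$. Also $\cS_Tu=\cS u^T$.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $(d,q)\ne(5,\infty)$. Extend $\mb f$ to a compactly supported element of $\cB^s_{q,r}(\R^d)$ of comparable norm. This space embeds in $\cB^{s_q}_{q,1}$. In the latter, dilations are locally uniformly bounded and $\mb f$ is a limit of test functions. So $T\mapsto\mb f^T$ is continuous there.

Apply Proposition \ref{couple} with $\mb f_T=\mb f^T$ and undo the scaling. We obtain a solution in $\Gamma_T$ with $\cS_Tu=\Psi+\cS w$. Let $\beta=\beta_\infty$. The bounds on the parameters, estimate \eqref{conv} and the convergence follow from Lemmas \ref{roughlem} and \ref{mod}, since $\cH\subset\cB^s_{2,r}(\B)$. By Lemma \ref{uniq}, the solution is unique and $T$ is the blowup time.

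If $(d,q)=(5,\infty)$, choose $\tilde q<\infty$ with $\gamma<s-s_{\tilde q}$ and use $\cB^s_{\infty,r}(\B_{R_0})\subset\cB^s_{\tilde q,r}(\B_{R_0})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We run the construction of Section 7 in the space $\cB^{\bar s}_{2,1}$, where $\bar s$ is a large fixed number. Thus $\|\cdot\|_*$ is the norm of $\cB^{s_2}_{2,1}$. We apply Proposition \ref{couple} to constant families $\mb f_T=\mb f$ of Schwartz data with $\|\mb f\|_*\lesssim\eps$. The perturbation in \eqref{data} is then $\mb f^{1/T}$, whose norms are comparable to those of $\mb f$. By \eqref{wdec}, the solution is the classical one and converges to $\mb U_\beta$ with $\beta=\beta_\infty$.

\medskip
\emph{Step 1: a conserved functional.} Let $z=\partial_{\beta_1}u_{1,\beta}|_{\beta=\beta_0}$. It solves \eqref{lin} and is homogeneous of degree $-a$ about $(1,0)$. Let $Q=(1-t)^2-|x|^2$. Let $\Xi$ be a nonzero real distribution on $\R$ which is supported in $[0,\infty)$ and homogeneous of degree $a-n$. One may take the analytic continuation of $y_+^\lambda/\Gamma(\lambda+1)$ to $\lambda=a-n$. For $t<1$, the distribution $Z:=z\,\Xi(Q)$ is supported in the cone and satisfies
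\[
(\Box-V)Z=z\big(4Q\,\Xi''(Q)+(2d+2-4a)\,\Xi'(Q)\big)=0,
\]
because $y\,\Xi''=(a-n-1)\Xi'$. Define
\[
\Omega(\mb e):=\jp{Z(0),e_2}-\jp{\partial_tZ(0),e_1}.
\]
These distributions have finite order and support in $\overline\B$. So $\Omega$ is bounded on $\cB^{\bar s-1}_{2,1}(\B)$ if $\bar s$ is large.

Let $v$ be a smooth solution of \eqref{lin} near $\{0\}\times\overline\B$. The Wronskian $\jp{Z,\partial_tv}-\jp{\partial_tZ,v}$ is constant in $t$, and by homogeneity it equals $\Omega(\cS v(\tau))$. Hence $\Omega\mb L=0$ on smooth pairs. By density the same holds on $\cB^{\bar s}_{2,1}(\B)$, and $\Omega\mb S(\tau)=\Omega$ on $\cH$. Proposition \ref{spec} now implies $\Omega=\Omega\mb Q$ on $\cH$. In particular $\Omega(\mb g)=0$.

\medskip
\emph{Step 2: the change of the boost.} Applying $\Omega$ to \eqref{param} gives
\[
\Omega\big(\mb D(\beta_0)(\beta-\beta_0)\big)=\Omega(P_{<K}\mb f)+\int_0^\infty\Omega(\mb G)\,d\tau+O(\eps^2).
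\]
Let $b_0$ be the function $b$ built from $\Psi\equiv\mb U_{\beta_0}$. Define $\bar w$ and $\bar G$ by \eqref{rough} and \eqref{G}, with $F$ replaced by $pb_0^{p-1}\bar w$. The proof of Lemma \ref{roughlem} applies to this linear system. Since $\|\Psi-\mb U_{\beta_0}\|_{L^\infty\cH}\lesssim\eps$, it also gives
\[
\sum_N\|w_N-\bar w_N\|_{X_N}+\|\mb G-\bar{\mb G}\|_{L^1\cH}\lesssim\eps^2 .
\]
In the cone $\Box\bar w=V\bar w-\bar G$, so $\frac d{d\tau}\Omega(\cS\bar w)=-\Omega(\bar{\mb G})$. By \eqref{wdec}, $\Omega(\cS\bar w)\to0$. Therefore $\int_0^\infty\Omega(\bar{\mb G})\,d\tau=\Omega(P_{\ge K}\mb f)$, and we arrive at
\begin{equation}\label{drift}
|\Omega(\mb f)|\lesssim|\beta-\beta_0|+\eps^2 .
\end{equation}

\medskip
\emph{Step 3: proof of (i).} Since $\Xi'$ does not vanish near zero, there is $\zeta\in C_c^\infty((-1,1))$ with $\jp{\Xi,\zeta'}=1$. For small $\lambda$ put
\[
g_\lambda(x):=\lambda^{n-a-1}\,\zeta'\Big(\frac{1-|x|^2}\lambda\Big)z(0,x).
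\]
Polar coordinates and the homogeneity of $\Xi$ show that
\[
\Omega(0,g_\lambda)\longrightarrow\frac12\int_{\mathbb S^{d-1}}z(0,\omega)^2d\omega>0\qquad(\lambda\to0).
\]
For every $q$ we have $\|\partial^\alpha g_\lambda\|_q\lesssim\lambda^{s_q-1-|\alpha|}$. Because of the derivative on $\zeta$, we can also write $g_\lambda=\operatorname{div}g^{(1)}+g^{(2)}$ with $\|g^{(1)}\|_q+\|g^{(2)}\|_q\lesssim\lambda^{s_q}$. Consequently
\[
N^{s_q-1}\|P_Ng_\lambda\|_q\lesssim\min\{N\lambda,(N\lambda)^{-1}\}.
\]
For a large integer $J$ take
\[
\mb f=\Big(0,\ \frac\eps J\sum_{j=J+1}^{2J}g_{2^{-j}}\Big).
\]
Then $\|\mb f\|_*\lesssim\eps$, $\|\mb f\|_{\cB^{s_q}_{q,r}}\lesssim\eps J^{1/r-1}$ and $\Omega(\mb f)\gtrsim\eps$. Fix $\eps$ so small that \eqref{drift} forces $|\beta-\beta_0|\gtrsim\eps$, and let $J\to\infty$.

\medskip
\emph{Step 4: proof of (ii) and (iii).} Let $\phi$ be a real Schwartz function with $\phi(0)=-1$ and Fourier support in $1\le|\xi|\le2$. For dyadic $A\ge K$ and $N\ge2A$, put $t_1=1-A/N$ and
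\[
w^0(t)=\eps N^a\cos((t-t_1)|D|)[\phi(N\cdot)],\qquad\mb f=w^0[0].
\]
Lemma \ref{kernel}, Plancherel's theorem and interpolation give, for all $s,q,r$ and uniformly in $A$,
\begin{equation}\label{pulse}
\|\mb f\|_{\cB^s_{q,r}}\lesssim\eps N^{s-s_q}.
\end{equation}
In particular $\|\mb f\|_*\lesssim\eps$. The cutoffs $\eta_M(t_1)$ equal one at the frequencies of $w^0$. By \eqref{infty}, \eqref{env} and \eqref{pers},
\[
\|w(t_1)-w^0(t_1)\|_\infty\le C(K^{-1/2}+\eps)\,\eps N^a,
\]
with $C$ independent of $K$. We may take $K$ large. At $\tau_1=\log(N/A)$ the first component of $\cS w$ is then at most $-\frac12\eps A^a$ on a ball $|y|\le c_0/A$. On the other hand, $|\Psi_1-U_\beta|\le C'\eps$ on $\B$, with $C'$ independent of $A$ and $N$.

For (ii), fix $\eps$ and choose $A$ so large that the first component of $\cS_Tu(\tau_1)$ is at most $-1$ on this ball. All $U_{\beta'}$ are positive, so the distance to the family is bounded below independently of $N$. Now let $N\to\infty$ in \eqref{pulse}.

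For (iii), fix $A$ with $\frac12A^a\ge C'+1$. Then $\|\cS_Tu(\tau_1)-\mb U_\beta\|_{L^2\times L^2}\gtrsim\eps$ for all small $\eps$. Take $\eps=\delta'N^{s_q-s}$ with $\delta'$ small. By \eqref{pulse}, estimate \eqref{conv} would give $1\lesssim N^{s-s_q-\gamma}$ for all large $N$. This forces $\gamma\le s-s_q$.
\end{proof}

\end{document}
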